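\documentclass{amsart}
\usepackage{amssymb,euscript,hyperref}
\numberwithin{equation}{section}
\renewcommand{\subsection}[1]{\par\medskip\noindent\refstepcounter{subsection}{\bf (\arabic{section}\alph{subsection}) #1.}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{scholium}[theorem]{Scholium}
\newcommand{\bC}{\mathbb C}\newcommand{\bF}{\mathbb F}\newcommand{\bK}{\mathbb K}
\newcommand{\bP}{\mathbb P}\newcommand{\bQ}{\mathbb Q}\newcommand{\bZ}{\mathbb Z}
\newcommand{\sB}{\EuScript B}\newcommand{\sC}{\EuScript C}\newcommand{\sD}{\EuScript D}
\newcommand{\sF}{\EuScript F}\newcommand{\sH}{\EuScript H}\newcommand{\sP}{\EuScript P}
\newcommand{\sT}{\EuScript T}\newcommand{\sW}{\EuScript W}
\newcommand{\HH}{\mathit{HH}}\newcommand{\CC}{\mathit{CC}}\newcommand{\CO}{\mathit{CO}}
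\newcommand{\HF}{\mathit{HF}}\newcommand{\CF}{\mathit{CF}}\newcommand{\SH}{\mathit{SH}}
\newcommand{\cl}{\mathit{cl}}
\renewcommand{\hom}{\mathit{hom}}

\title[Integrality and convergence]{Integrality and convergence for Fukaya categories of Calabi-Yau hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For an anticanonical Lefschetz pencil on a Fano manifold, we show that the Fukaya category of a smooth member is obtained from a polynomial family over the integers, by a change of variables which is integral and convergent.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Overview}
The $A_\infty$-operations in the Fukaya category of a closed Calabi-Yau manifold are formal series in the Novikov parameter $q$. Their definition gives no reason why they should converge, or be related to each other. Mirror symmetry predicts that in a suitable model, all of them are polynomials with integer coefficients in finitely many fixed series, the components of the mirror map. Results of this kind are known in cases where homological mirror symmetry has been proved, see for instance \cite{sheridan15,ghhps}.

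The closest approach to a general statement is Seidel's paper \cite{seidel8}, which concerns members of anticanonical Lefschetz pencils. It asserts that the Fukaya category of vanishing cycles is defined over a ring $\bQ[f,g_1^{\pm1},\dots,g_r^{\pm1}]$, whose generators solve differential equations built from Gromov-Witten invariants. That result has three limitations. First, its proof refers to two preprints which, as far as we know, have not appeared, and \cite{seidel8} accordingly describes itself as an announcement. Secondly, the method integrates connections, so it cannot work over $\bZ$. Thirdly, convergence is obtained only under additional hypotheses on Gromov-Witten invariants.

We prove polynomiality without using those preprints, over the integers, and with convergent generators. The direction of the argument is opposite to that in \cite{seidel8}. We first construct a polynomial family from exact Floer theory, in which $q$ does not occur. Then we show that this family contains every uncurved deformation of the category of vanishing cycles, hence in particular the one we are interested in. Separately, we solve Seidel's differential equations in closed form, in terms of the classical mirror map. What we do not obtain unconditionally is that his generators agree with ours; see Section (1d).

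\subsection{Setup}
Let $X$ be a complex Fano manifold of dimension $n \geq 3$, with a Lefschetz pencil of anticanonical divisors. Write $\bar M$ for a smooth member, $\delta M \subset \bar M$ for the base locus, and $M = \bar M \setminus \delta M$. The symplectic class of $\bar M$ is $\omega = [\delta M]$. Blowing up the base locus gives a Lefschetz fibration $\tilde E \to \bP^1$, with exceptional divisor $\delta\tilde E = \bP^1 \times \delta M$. By the Lefschetz theorem, $H^1(\bar M) = 0$ and $\delta M$ is connected. Let $\iota$ be the Fano index, and choose a basis
\begin{equation}
D_0,\dots,D_r \text{ of } H^2(X;\bZ), \qquad c_1(X) = \iota D_0.
\end{equation}

Take a basis of vanishing cycles $V_1,\dots,V_m \subset M$. (We have $m>0$, since the Hodge bundle of $\tilde E \to \bP^1$ has degree one.) They form a full subcategory $\sB$ of the $\bZ$-graded Fukaya category of $M$, with integer coefficients. We arrange that $\CF^*(V_i,V_i) = \bZ e_i \oplus \bZ p_i$, with generators in degrees $0$ and $n-1$. The relative Fukaya category \cite{ps}, which counts discs $u$ in $\bar M$ with $q^{u \cdot \delta M}$, gives a deformation $\sB_q$ over $\bZ[[q]]$. This has no curvature term, for degree reasons if $n>3$, and by \cite[Lemma 2.8]{seidel8} if $n = 3$ (that Lemma is independent of the missing preprints). The directed subcategory is
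\begin{equation} \label{eq:directed}
\sC = \bigoplus_i \bZ e_i \oplus \bigoplus_{i<j} \CF^*(V_i,V_j) \subset \sB.
\end{equation}
Its generators are given weight $0$, and the other generators of $\sB$ weight $-1$.

\subsection{Integrality and convergence}
Here is the main result.

\begin{theorem} \label{th:main}
There are power series
\[
f \in q + q^{\iota+1}\bZ[\tfrac1\iota][[q^\iota]], \qquad g_0 = (f/q)^\iota,\ g_1,\dots,g_r \in 1 + q^\iota\bZ[[q^\iota]],
\]
with the following properties.

(i) Over $\bZ[[q]]$, $\sB_q$ is isomorphic to an $A_\infty$-structure all of whose coefficients lie in $\bZ[q,g_0^{\pm1},\dots,g_r^{\pm1}]$.

(ii) Over $\bZ[\frac1\iota][[q]]$, $\sB_q$ is isomorphic to an $A_\infty$-structure all of whose coefficients lie in $\bZ[f,g_1^{\pm1},\dots,g_r^{\pm1}]$. Its operations do not decrease weights, and the part which increases them by $w$ has degree $\leq w$ in $f$.

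(iii) The series $f,g_0,\dots,g_r$ have positive radius of convergence.
\end{theorem}

If $b_2(X) = 1$, part (ii) involves the single function $f$. If moreover $\iota = 1$, it says that $\sB_q$ is defined over $\bZ[f]$. Since only finitely many series occur, all operations converge on a common disc. The proof gives a little more:

\begin{corollary} \label{th:holomorphic}
The Fukaya category of $\bar M$ over $\bC((q))$ is split-generated by a holomorphic family of $A_\infty$-categories, parametrized by a disc $|q|<\epsilon$. The members with $q \neq 0$ are smooth and proper.
\end{corollary}

\subsection{The mirror map}
For $A \in H_2(X)/\mathit{torsion}$, write $|A| = c_1(X) \cdot A$. The coefficient of $A$ in the small $J$-function of $X$ has the form
\begin{equation}
J_A(z) = a_A z^{-|A|} + b_A z^{-|A|-1} + \cdots, \qquad a_A \in \bQ,\ \ b_A \in H^2(X;\bQ),
\end{equation}
with $J_0 = 1$. Writing $H_j = 1 + \cdots + 1/j$, set
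\begin{equation} \label{eq:periods}
F = \sum_A |A|!\, a_A\, y^A, \qquad l = F^{-1}\sum_A |A|!\,\big(b_A + H_{|A|}\, a_A\, c_1(X)\big)\, y^A.
\end{equation}
The classical mirror map of $\bar M$ is $Q^A = y^A \exp(l \cdot A)$. Invert it, specialize to $Q^A = q^{|A|}$, and write the outcome as
\begin{equation}
y^A = f_{\cl}^{|A|}\, g_{\cl,1}^{D_1 \cdot A} \cdots g_{\cl,r}^{D_r \cdot A}, \qquad f_{\cl} \in q + q^{\iota+1}\bQ[[q^\iota]].
\end{equation}

\begin{theorem} \label{th:schwarz}
As the solutions of the differential equations in \cite[Theorems 1.3 and 1.15]{seidel8}, one can take $f_{\cl}, g_{\cl,1},\dots,g_{\cl,r}$.
\end{theorem}

This answers the question raised in \cite[Remark 1.7]{seidel8}, for any $b_2(X)$. The equations are recalled in Section \ref{sec:lefschetz}.

The ideal statement would be that Theorem \ref{th:main} holds with the classical mirror map in place of $(f,g_k)$. We fall short of that. Our series are characterized as the inverse period map of the polynomial family, see \eqref{eq:period-map}, and to compare them with \eqref{eq:periods} we need one of the announced results from \cite{seidel8}. The following is the only conditional statement in this paper.

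\begin{corollary} \label{th:conditional}
Suppose that the enumerative hypothesis of \cite[Theorem 1.3]{seidel8} holds, which is automatic for $b_2(X) = 1$, and assume the conclusion of \cite[Proposition 2.18]{seidel8}. Then $g_1 = \cdots = g_r = 1$, and $f_{\cl} = f/(1+bf)$ for an integer $b$, which is zero if $\iota>1$. In particular, $f_{\cl}^\iota \in \bZ[[q]]$.
\end{corollary}

\subsection{Structure of the paper}
Section \ref{sec:argument} derives parts (i) and (ii) of Theorem \ref{th:main} from four propositions. One of them is algebraic, and proved in Section \ref{sec:algebra}; the others are Floer-theoretic, and proved in Section \ref{sec:floer}. Convergence is the subject of Section \ref{sec:convergence}. Section \ref{sec:lefschetz} contains the Gromov-Witten computation.

Several ideas are borrowed. Our polynomial family is a noncommutative pencil in Seidel's sense; the notion and its obstruction theory are from \cite{seidel2}, and a geometric construction is in \cite{seidel6}. Lemma \ref{th:vanishing} proves the vanishing result which \cite{seidel8} quotes from one of the missing preprints. Bai and Seidel have announced related work, based on twisted Hochschild pairings \cite{bai}. Versality arguments for relative Fukaya categories are due to Seidel and Sheridan \cite{seidel02,sheridan20}, and were used over $\bZ$ in \cite{ghhps} to prove integrality of mirror maps. Proposition \ref{th:hh} has a precedent for Milnor fibres in the work of Lekili and Ueda \cite{lu}. Bimodule versions of the Dehn twist triangle appear in \cite{mw,zhang}. The use of nilpotence and noncommutative Hodge theory in Section \ref{sec:convergence} is inspired by \cite{gpes}.

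\section{The argument\label{sec:argument}}

\subsection{$B$-fields}
Set $R = \bZ[x_0^{\pm1},\dots,x_r^{\pm1}]$, and represent the $D_k$ by line bundles on $X$. All our Lagrangian submanifolds are spheres or discs of dimension $\geq 2$. Trivialize the line bundles over each of them, and compatibly along each generator of a Floer complex. Every curve $u$ then has relative Chern numbers $D_k \cdot u$, and we count it with $\prod_k x_k^{D_k \cdot u}$. This defines $\sB_R$ over $R$, which reduces to $\sB$ at $x = 1$. For a homomorphism $b: R \to \bF$ to a field, write $\sB_b$ for the specialization. We make $\sB_R$ strictly unital by a formal diffeomorphism (\cite[Lemma 2.1]{seidel04}, or \cite[Lemma 8.5]{seidel8} over rings), and transform $\sB_q$ accordingly.

\begin{convention}
The results about Dehn twists and wrapped categories quoted in Section \ref{sec:floer} are stated in the literature without $B$-fields. We use them with the coefficients just described. This requires no change in their proofs, since $\prod_k x_k^{D_k \cdot u}$ is a unit, is locally constant on moduli spaces, and is multiplicative under gluing.
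\end{convention}

The $\iota$-th power of our $0$-th line bundle has a section over $\bar M$ which cuts out $\delta M$. Comparing it with the chosen trivializations assigns an integer $\nu(a)$ to each generator, such that a disc with inputs $a_1,\dots,a_d$ and output $a_0$ satisfies
\begin{equation} \label{eq:nu}
\iota D_0 \cdot u = u \cdot \delta M + \nu(a_1) + \cdots + \nu(a_d) - \nu(a_0).
\end{equation}
Hence $\nu$ is an extra grading of $\sB_R$, where $\nu(x_0) = \iota$ and $\nu(x_k) = 0$ for $k>0$. It is also a $(\bZ/\iota)$-grading of $\sB_q$, with $\nu(q) = -1$.

\subsection{Three Floer-theoretic facts}
Let $\sC_R \subset \sB_R$ be the directed subcategory, and consider the bimodule
\begin{equation} \label{eq:twist}
\sT_R = \mathit{Cone}\big(\sB_R \otimes_{\sC_R} \sB_R \longrightarrow \sB_R\big).
\end{equation}

\begin{proposition} \label{th:monodromy}
There is a quasi-isomorphism of bimodules $\sT_R \simeq \sB_R[2]$. It turns the canonical map $\sB_R \to \sT_R$ into a class $\theta \in \HH^2(\sB_R)$ which raises $\nu$ by $1$.
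\end{proposition}

We also write $\theta$ for the specializations of this class.

\begin{proposition} \label{th:hh}
For any $b: R \to \bF$, the closed-open map $\CO: H^j(M;\bF) \to \HH^j(\sB_b)$ is an isomorphism for $j \leq 1$. If all $b(x_k) = 1$, it is also injective for $j = 2,3$, and $\HH^2(\sB_b) = \CO(H^2(M;\bF)) \oplus \bF\theta$ with $\theta \neq 0$.
\end{proposition}

\begin{proposition} \label{th:first-order}
Let $\kappa_1 \in \HH^2(\sB)$ be the first order deformation class of $\sB_q$. After fixing the sign of $\theta$, we have $\kappa_1 = \theta + \CO(\beta)$ for some $\beta \in H^2(M;\bZ)$.
\end{proposition}

\subsection{The pencil}
Let $\CC$ be the reduced Hochschild complex of $\sB_R$, and $W^w \subset \CC$ the subcomplex of cochains which increase weights by at least $w$.

\begin{proposition} \label{th:pencil}
(i) Each $\CC/W^w$ is free of finite rank. Moreover, $H^j(W^w) = 0$ for $w \geq 0$ and $j<2w$. This remains true over any $R$-algebra, and after adding to the $A_\infty$-structure any terms which strictly increase weights.

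(ii) There is an uncurved $A_\infty$-structure $\mu_t = \mu_{(0)} + t\mu_{(1)} + t^2\mu_{(2)} + \cdots$ in which $\mu_{(0)}$ is the structure of $\sB_R$, $\mu_{(1)}$ represents $\theta$, and for $j>0$ the cochain $\mu_{(j)}$ lies in $W^j$ and raises $\nu$ by $j$.
\end{proposition}

An operation with $d$ inputs can increase weights by at most $d$. Therefore $\mu_t$ is polynomial in $t$, and defines an $A_\infty$-category $\sD(x_0,\dots,x_r,t)$ over $R[t]$. For a unit $\lambda$, multiplying each generator $a$ by $\lambda^{\nu(a)}$ gives
\begin{equation} \label{eq:scaling}
\sD(x_0,x_1,\dots,x_r,t) \cong \sD(\lambda^\iota x_0,x_1,\dots,x_r,\lambda^{-1}t).
\end{equation}
At $(x,t) = (1,0)$, the derivative $\partial_t\mu_t$ represents $\theta$. By the divisor property of closed-open maps, $x_k\partial_{x_k}\mu_t$ represents $\CO(D_k)$.

\begin{lemma} \label{th:versal}
Any class in $\HH^2(\sB)$ with zero curvature component is an integer linear combination of $\theta,\CO(D_0),\dots,\CO(D_r)$.
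\end{lemma}

\begin{proof}
Set $x = 1$. By Proposition \ref{th:pencil}(i), the projection $\CC \to \CC/W^2$ is bijective on cohomology in degrees $\leq 2$, and injective in degree $3$. This holds over $\bZ$ as well as over any field. Take a Morse complex $C^*(M)$, and consider
\[
(\CO,\theta): C^*(M) \oplus \bZ[-2] \longrightarrow \CC/W^2.
\]
Its cone is a finite complex of free abelian groups. By Proposition \ref{th:hh}, that cone has no cohomology in degrees $\leq 2$ over any field, hence none over $\bZ$. Therefore $\HH^2(\sB) = H^2(M;\bZ) \oplus \bZ\theta$.

The curvature component of $a\theta + \CO(\beta)$ consists of the restrictions $\beta|V_i$. Let $E \subset X$ be the complement of another smooth member of the pencil. Up to homotopy, $E$ is obtained from $M$ by attaching $n$-cells along the $V_i$. If all $\beta|V_i$ vanish, $\beta$ therefore extends to $E$. It extends further to $X$, because $H^3(X,E) \cong H^1(\bar M) = 0$.
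\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}(i) and (ii)]
We construct integral series $\hat f \in q + q^2\bZ[[q]]$ and $\hat g_k \in 1 + q\bZ[[q]]$ such that $\sB_q \cong \sD(\hat g_0,\dots,\hat g_r,\hat f)$. Suppose that after applying a formal diffeomorphism to $\sB_q$, the two structures agree modulo $q^j$. For $j = 1$, this holds with $\hat f = 0$ and $\hat g_k = 1$. Their difference at order $q^j$ is a Hochschild cocycle for $\sB$, without curvature component. By Lemma \ref{th:versal}, its class is $a\theta + \sum_k a_k\CO(D_k)$, with integer coefficients. Replace $\hat f$ by $\hat f + aq^j$, and $\hat g_k$ by $\hat g_k(1 + a_kq^j)$. The remaining difference at order $q^j$ is the coboundary of a cochain $h$, whose length zero part vanishes since $\CF^1(V_i,V_i) = 0$. The formal diffeomorphism $\mathit{id} \pm q^jh$ removes that difference. No denominators appear, and the process converges $q$-adically.

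For $j = 1$, Proposition \ref{th:first-order} gives $a = 1$. We can also take all choices homogeneous for $\nu$ modulo $\iota$. Then $\hat f/q$ and the $\hat g_k$ are series in $q^\iota$. Set
\[
f = \hat g_0^{1/\iota}\hat f, \qquad g_0 = \hat g_0(\hat f/q)^\iota, \qquad g_k = \hat g_k \ \text{ for } k>0.
\]
Applying \eqref{eq:scaling} with $\lambda = \hat f/q$, respectively with $\lambda = \hat g_0^{-1/\iota}$, yields
\begin{align}
& \sB_q \cong \sD(g_0,g_1,\dots,g_r,q) && \text{over } \bZ[[q]], \\
& \sB_q \cong \sD(1,g_1,\dots,g_r,f) && \text{over } \bZ[\tfrac1\iota][[q]]. \label{eq:model}
\end{align}
The bound on degrees in $f$ holds because $\mu_{(j)} \in W^j$.
\end{proof}

\section{Constructing the noncommutative pencil\label{sec:algebra}}

This section proves Proposition \ref{th:pencil}. We drop the subscript $R$, so that $\sB$, $\sC$ and $\sT$ are defined over $R$. Besides Propositions \ref{th:monodromy} and \ref{th:hh}, we use the weak Calabi-Yau property $\sB_b \simeq \sB_b^\vee[1-n]$, see \cite[Section 12j]{seidel04}.

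\subsection{A vanishing result}
Consider the $\sC$-bimodule $\sP = (\sB/\sC)[-1]$, which sits in an exact triangle $\sP \to \sC \to \sB$. With tensor powers and morphisms taken in the category of $\sC$-bimodules, set
\begin{equation}
K_w = \hom(\sP^{\otimes w},\sC) \ \ (w \geq 0), \qquad K_{-1} = \hom(\sC,\sP), \qquad N = \hom(\sC,\sB).
\end{equation}
We use reduced bar constructions. Since $\sC$ is directed, these are finite complexes of free $R$-modules. The triangle $\sB \otimes_{\sC} \sB \to \sB \to \sT$ and Proposition \ref{th:monodromy} give a long exact sequence
\begin{equation} \label{eq:gysin}
\cdots \to \HH^{j-2}(\sB) \xrightarrow{\ \theta\ } \HH^j(\sB) \longrightarrow H^j(N) \longrightarrow \HH^{j-1}(\sB) \xrightarrow{\ \theta\ } \cdots
\end{equation}
whose second map is restriction of inputs to $\sC$. The same holds after any specialization.

\begin{lemma} \label{th:vanishing}
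For $w \geq 0$, we have $K_w \simeq \hom(\sP^{\otimes w+1},\sP)$, and $K_w$ is homotopy equivalent to a complex of projective $R$-modules in nonnegative degrees. Moreover, $H^1(K_0) = 0$.
\end{lemma}

\begin{proof}
We first work over a residue field $\bF$ of $R$. By directedness, the Hochschild homology of $\sC$ is $\bF^m$ in degree zero, and so is its dual $H^*\hom(\sC,\sC^\vee)$. Hence the map $\sB \simeq \sB^\vee[1-n] \to \sC^\vee[1-n]$ is nullhomotopic on $\sC$. The induced map from $\sB/\sC$ is a quasi-isomorphism, by Poincar\'e duality. This shows that $\sP \simeq \sC^\vee[-n]$. Consequently, $\sP$ is invertible, and the cohomology of $K_{-1}$ is concentrated in degree $n$. Invertibility says that tensoring with $\sP$ gives a quasi-isomorphism $K_w \to \hom(\sP^{\otimes w+1},\sP)$.

The multiplication map $\sB \otimes_{\sC} \sB \to \sB$ has a section as a map of $(\sC,\sB)$-bimodules, induced by the inclusion $\sC \to \sB$. The cone of that section is $\sP[1] \otimes_{\sC} \sB$, which is therefore isomorphic to $\sT[-1] \simeq \sB[1]$. By iteration, $\sP^{\otimes w} \otimes_{\sC} \sB \simeq \sB$, and by adjunction,
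\[
\hom(\sP^{\otimes w},\sB) \simeq \hom_{(\sC,\sB)}(\sP^{\otimes w} \otimes_{\sC} \sB,\sB) \simeq \hom_{(\sC,\sB)}(\sB,\sB) \simeq N.
\]
Applying $\hom(\sP^{\otimes w},\cdot)$ to $\sP \to \sC \to \sB$ now gives exact triangles
\begin{equation} \label{eq:k-triangle}
K_{w-1} \longrightarrow K_w \longrightarrow N, \qquad w \geq 0.
\end{equation}
By \eqref{eq:gysin} and Proposition \ref{th:hh}, $N$ has no cohomology in negative degrees, and $H^0(N) = \bF$. By induction, no $K_w$ has cohomology in negative degrees; and $H^0(K_0)$ is spanned by the identity.

Since this is true over every residue field, the first two claims hold over $R$. It also follows that the cone of the unit map $R \to K_0$ is homotopy equivalent to a complex of projectives in degrees $\geq 1$. Hence $H^1(K_0)$ is torsion-free. Finally, specialize to $x = 1$ and $\bF = \bQ$. There, $\HH^1(\sB) = H^1(M;\bQ) = 0$ and $\theta \neq 0$, so $H^1(N) = 0$ by \eqref{eq:gysin}, and $H^1(K_0) = 0$ by \eqref{eq:k-triangle}. By semicontinuity, $H^1(K_0)$ vanishes at the generic point of $\mathrm{Spec}(R)$. Being torsion-free, it is zero.
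\end{proof}

\subsection{Obstruction theory}
The following argument is modelled on \cite[Section 2]{seidel2}. The difference is that we start from the cocycle $\theta$ rather than from a bimodule map, so there is no first order condition to check.

\begin{proof}[Proof of Proposition \ref{th:pencil}]
(i) A cochain of pure weight $w \geq 0$ has components of two kinds. Either there are $w$ inputs from $\sB/\sC$ and the output is in $\sC$; or there are $w+1$ such inputs and the output is in $\sB/\sC$. By directedness, only finitely many components exist. Those of the second kind form a subcomplex, which gives a short exact sequence
\begin{equation} \label{eq:graded}
0 \to \hom(\sP^{\otimes w+1},\sP)[-2w-1] \longrightarrow W^w/W^{w+1} \longrightarrow K_w[-2w] \to 0.
\end{equation}
By Lemma \ref{th:vanishing}, the middle term has no cohomology in degrees $<2w$, after any base change. The filtration is complete, so the same is true of $W^w$. Terms in the $A_\infty$-structure which strictly increase weights do not affect \eqref{eq:graded}.

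(ii) Let $U$ be the kernel of the restriction $\CC \to N$. It contains $W^1$, and $U/W^1 = \hom(\sP,\sP)[-1]$. By \eqref{eq:gysin}, $\theta$ has a representative in $U$. Since $H^2(U/W^1) = H^1(K_0) = 0$, it has a representative $\mu_{(1)} \in W^1$.

Suppose that $\mu_{(1)},\dots,\mu_{(j-1)}$ have been constructed, for some $j \geq 2$. The $A_\infty$-equation at order $t^j$ prescribes the coboundary of $\mu_{(j)}$ to be, up to sign, the sum of Gerstenhaber compositions
\[
\textstyle\sum_{0<i<j} \mu_{(i)} \circ \mu_{(j-i)} \in W^j.
\]
By the equations at lower order, this is a cocycle of degree $3$. As $3<2j$, part (i) provides a solution $\mu_{(j)} \in W^j$. At each step, we may keep only the component which raises $\nu$ by $j$. Cochains in $W^1$ have no curvature component.
\end{proof}

\section{Floer theory\label{sec:floer}}

\subsection{Dehn twists}
Let $V \subset M$ be a Lagrangian sphere, $\tau_V$ its Dehn twist, and $T_VL = \mathit{Cone}(\HF^*(V,L) \otimes V \to L)$ the algebraic twist, over a field. For a closed exact brane $L$, counting sections of the standard Lefschetz fibration with one critical point gives $c_L \in \HF^0(L,\tau_VL)$. Seidel's theorem \cite[Section 17]{seidel04} says:
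\begin{equation} \label{eq:seidel}
\text{$c_L$ extends to an isomorphism } T_VL \longrightarrow \tau_VL.
\end{equation}
The same morphism is an isomorphism in the wrapped category when $L$ is a conical Lagrangian disc. Indeed, cocore discs generate that category (see below), so it suffices to test against finitely wrapped copies of them and pass to the direct limit. For each test, one can close up both discs by attaching Weinstein handles, which does not change the Floer complexes, and then apply \eqref{eq:seidel}.

The boundary of $M$ is a circle bundle over $\delta M$, and after a Liouville deformation, its Reeb flow is periodic. The product $\tau_{V_1}\cdots\tau_{V_m}$ is isotopic to the fibred twist along that boundary, composed with the shift $[2]$; see \cite[Section 19]{seidel04}. The amount of shift reflects the fact that sections of $\tilde E \to \bP^1$ have vertical Chern number $-1$. The fibred twist fixes compact Lagrangians, and moves conical ones by a conical Hamiltonian isotopy. Hence, for all $L$ under consideration,
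\begin{equation} \label{eq:shift}
TL := T_{V_1}\cdots T_{V_m}L \cong L[2].
\end{equation}

\begin{proof}[Proof of Proposition \ref{th:monodromy}]
Let $\sF$ be the Fukaya category of Lagrangian spheres in $M$, over $R$, and let $V$ be one of the $V_i$. Write
\[
\sT_V = \mathit{Cone}\big(\sF(V,\cdot) \otimes \sF(\cdot,V) \to \sF\big), \qquad \Gamma_V = \CF^*(\cdot,\tau_V\,\cdot).
\]
Take the family of boundary-punctured discs with one interior marked point, as in the definition of $\CO$, and equip it with standard Lefschetz fibrations whose critical value is that point. Counting sections gives a bimodule map $\sF \to \Gamma_V$ with leading terms $c_L$. By the Yoneda Lemma, its composition with $\sF(V,\cdot) \otimes \sF(\cdot,V) \to \sF$ is classified by an element of $\HF^0(V,\tau_VV) = H^{2-n}(V;R) = 0$. So our map extends to $\phi: \sT_V \to \Gamma_V$.

We claim that $\phi$ is a quasi-isomorphism. This can be checked over residue fields, one object $L$ at a time. Suppose first that $L$ is not isomorphic to a shift of $V$. Then the point class $p \in \HF^{n-1}(V,V)$ acts trivially on $\HF^*(V,L)$. Otherwise, Poincar\'e duality would make a shift of $V$ a direct summand of $L$, and $L$ is indecomposable. Composing $\phi_L$ with the inverse of \eqref{eq:seidel} gives an endomorphism of $T_VL$ which fixes the map from $L$. It is therefore of the form $\mathit{id} + a\pi$, where $\pi: T_VL \to \HF^*(V,L) \otimes V[1]$ is the projection. Write
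\[
\pi a = A \otimes e + B \otimes p, \qquad A,B \in \mathit{End}(\HF^*(V,L)).
\]
The composition of $\pi a$ with evaluation is zero, and $p$ acts trivially, so $A = 0$. Then $\pi a$ and $a\pi$ are nilpotent, and $\phi_L$ is invertible.

There is some $V_j$, not isomorphic to a shift of $V$, with $\HF^*(V,V_j) \neq 0$. Otherwise, $TV$ would be a shift of $V$ by a positive multiple of $2-n$, contradicting \eqref{eq:shift}. We have shown that $\phi$ is invertible on $V_j$ and on $\tau_VV_j \cong T_VV_j$. By naturality, it is invertible on $\HF^*(V,V_j) \otimes V$, hence on $V$. That proves the claim.

Expanding the tensor product of $\sT_{V_1},\dots,\sT_{V_m}$ gives a sum over increasing sequences of indices, which on $\sB_R$ is the reduced bar model for \eqref{eq:twist}. The tensor product of the $\Gamma_{V_i}$ is the graph bimodule of $\tau_{V_1}\cdots\tau_{V_m}$, which restricts to $\sB_R[2]$. This gives the required quasi-isomorphism.

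By gluing, $\theta$ counts sections of the exact Lefschetz fibration with vanishing cycles $V_1,\dots,V_m$, over discs $S$ with an interior marked point $\zeta$. The fibrewise compactification of that fibration is the fibre sum of $S \times \bar M$ and $\tilde E$, formed at $\zeta$. It contains a divisor, made from $S \times \delta M$ and $\delta\tilde E$. Our sections are those which have intersection number zero with that divisor. On $\tilde E$, we have $c_1(X) = [\delta\tilde E] + [\bar M]$. Hence these sections satisfy \eqref{eq:nu} with $u \cdot \delta M$ replaced by $1$, which means that $\theta$ raises $\nu$ by $1$.
\end{proof}

\subsection{The first order deformation}
The class $\kappa_1$ counts discs with $u \cdot \delta M = 1$. As usual, it is independent of the perturbations, and we compute it by using the intersection point as the marked point $\zeta$.

\begin{proof}[Proof of Proposition \ref{th:first-order}]
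In the description of $\theta$ just given, pinch the neck of the fibre sum. We use almost complex structures for which the projections and divisors are holomorphic, and which are products on $\delta\tilde E = \bP^1 \times \delta M$. Before pinching, all sections are disjoint from the divisor and there is no sphere bubbling, by positivity of intersections.

A limit consists of a disc $u$ in $\bar M$, a section $v$ of $\tilde E$, and possibly spheres in fibres, together with the usual breaking. Their intersection numbers with the divisors add up to zero. That of $u$ is $\geq 0$, and that of a nonconstant sphere in a fibre is $\geq 1$. That of $v$ is $\geq -1$, with equality only for the constant sections in $\delta\tilde E$. This leaves three possibilities.

(a) $u \cdot \delta M = 1$, $v$ is a constant section, and there are no spheres. The constant sections are regular, since their normal bundle is $\EuScript O^{n-2} \oplus \EuScript O(-1)$, and they sweep out $\delta M$ once. So the contribution is $\kappa_1$.

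(b) $u \cdot \delta M = v \cdot \delta\tilde E = 0$, and there are no spheres. Then $u(\zeta) \in M$, so $v$ is disjoint from $\delta\tilde E$. Such sections sweep out a locally finite pseudo-cycle of codimension two in $M$, with class $\beta$. The contribution is $\CO(\beta)$.

(c) $u \cdot \delta M = 0$, $v$ is a constant section, and there is one sphere of degree one. Since $u$ avoids $\delta M$, that sphere must connect $u(\zeta)$ to $v$ inside $\bar M$. It is simple and not contained in $\delta M$. Such spheres sweep out a subset of codimension four, so this case has codimension two and generically does not occur.

In cases (a) and (b), the ordinary gluing theorem for an interior node applies. The parametrized moduli space therefore gives a Hochschild coboundary relating $\pm\theta$ to $\kappa_1 + \CO(\beta)$. Changing the sign of $\beta$, and if necessary that of $\theta$, completes the proof.
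\end{proof}

\subsection{The wrapped category}
Fix $b: R \to \bF$. The affine variety $M$ is Weinstein, and we use the following results about its wrapped Fukaya category. It is generated by the cocores \cite{cdgg,gpas}. It is homologically smooth, and the closed-open map from $\SH^*(M)$ to its Hochschild cohomology is a ring isomorphism \cite{ganatra13}. If it is nonzero, it is not proper \cite{ganatra21}; this last fact is needed only for trivial $b$.

Let $\sW$ be the full subcategory consisting of the cocores and the $V_i$. Between two generically placed Legendrians, there are finitely many Reeb chords up to full turns, and each turn adds $2$ to the degree. Hence $H^*(\sW)$ is bounded below. Write $\sT^k$ for the $\sW$-bimodule associated to the functor $T^k$ from \eqref{eq:shift}, and a vertical bar for restriction to $\sB_b$.

\begin{lemma} \label{th:restriction}
For each $j \geq 0$, the map $\hom(\sW,\sT^j) \to \hom(\sB_b,\sT^j|)$ is a quasi-isomorphism.
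\end{lemma}

\begin{proof}
The cone of the canonical map $\sW \to \sT^k$ is an iterated cone of shifts of Yoneda bimodules $\sW(V_{i'},\cdot) \otimes \sW(\cdot,V_i)$. On morphisms out of those bimodules, restriction is a quasi-isomorphism. After passing to the homotopy limit over $k$, it suffices to show that
\[
\mathrm{holim}_k\, \hom(\sT^k,\sT^j) \quad \text{and} \quad \mathrm{holim}_k\, \hom(\sT^k|,\sT^j|)
\]
are acyclic.

The complex $\hom(\sT^k,\sT^j)$ computes Hochschild cohomology with coefficients in $\sW(T^k\cdot,T^j\cdot)$. By \eqref{eq:shift}, the cohomology of that bimodule lies in degrees $\geq 2k-C$, for a constant $C$ independent of $k$. By smoothness, the same is true of its Hochschild cohomology, with another constant. So the first limit is acyclic.

The cohomology of $\sT^k|$ lies in degrees $\leq C-2k$. Hence $\mathrm{hocolim}_k\, \sT^k|$ is acyclic, and so is the second limit.
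\end{proof}

\begin{proof}[Proof of Proposition \ref{th:hh}]
The case $j = 0$ of Lemma \ref{th:restriction} shows that $\SH^*(M) \cong \HH^*(\sB_b)$. Consider the long exact sequence
\[
\cdots \to H^j(M;\bF) \longrightarrow \SH^j(M) \longrightarrow \SH^j_+(M) \longrightarrow H^{j+1}(M;\bF) \to \cdots
\]
The Morse-Bott spectral sequence for $\SH^*_+(M)$ starts with $\bigoplus_{k \geq 1} H^{*-2k}(\partial M)$, see \cite{gp}; in the presence of $b$, this has rank one local coefficients. Since $\partial M$ is connected, $\SH^j_+(M) = 0$ for $j \leq 1$, and $\dim \SH^2_+(M) \leq 1$. This proves the statements for $j \leq 1$, and injectivity for $j = 2$.

Now let $b$ be trivial, and suppose that $\theta^j = 0$ for some $j$. By Lemma \ref{th:restriction}, the map $\sW \to \sT^j$ is nullhomotopic. Then every object of $\sW$ is a summand of a twisted complex formed from the $V_i$. This would make $\sW$ proper and nonzero, which is impossible. So $\theta$ is not nilpotent. In contrast, all classes coming from $H^2(M;\bF)$ are nilpotent. It follows that $\SH^2_+(M)$ is spanned by the image of $\theta$, which is nonzero. The remaining claims can be read off from the long exact sequence.
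\end{proof}

\section{Convergence\label{sec:convergence}}

\subsection{Background}
We now use complex coefficients. Set $x_0 = 1$, and regard $\sD$ as a family over $S = (\bC^*)^r \times \bC$. By \eqref{eq:model}, $\sB_q$ is its pullback along the formal arc $\gamma = (g_1,\dots,g_r,f)$ through $s_0 = (1,\dots,1,0)$. Write $\bK = \bC((q))$ and $\sB_\bK = \sB_q \otimes \bK$. By Proposition \ref{th:pencil}(i), each Hochschild cohomology group of $\sD$ is computed by one of the finite complexes $\CC/W^w$. Hence flat base change and semicontinuity apply to those groups.

\begin{scholium} \label{th:hodge}
We quote the following results.

(a) The closed-open map $\mathit{QH}^*(\bar M;\bK) \to \HH^*(\sB_\bK)$ is a ring homomorphism, and takes $\omega$ to $[q\partial_q\mu]$. See \cite[Section 4]{gpes} and \cite{gs}.

(b) If $\sB_\bK$ is homologically smooth, it split-generates the Fukaya category, the closed-open map is bijective, and the open-closed map is an isomorphism of $\mathit{QH}^*$-modules. Its cyclic version identifies periodic cyclic homology of parity $n-1$ with $H^{\mathit{even}}(\bar M;\bK)$. The Hodge filtration becomes $F_j = H^{\leq 2j}$, and the Gauss-Manin connection becomes $q\partial_q - \omega \ast$. See \cite[Section 1]{gs}.

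(c) For a smooth and proper $A_\infty$-category over a smooth affine complex variety, periodic cyclic homology is a vector bundle. It has a Hodge filtration by subbundles, whose graded pieces are Hochschild homology, and all this is compatible with base change \cite{mathew}. It carries a flat connection, which acts on the graded pieces by cap product with the Kodaira-Spencer class, up to sign \cite{getzler}. That connection has regular singularities; this is proved in \cite{pvv} over curves, where regularity can be tested \cite{deligne}.
\end{scholium}

\begin{lemma} \label{th:smooth}
There is an affine open subset $S^\circ \subset S$, containing the generic point of $\gamma$, over which $\sD$ is homologically smooth.
\end{lemma}

\begin{proof}
Let $\kappa = [\partial_q\mu] \in \HH^2(\sB_q)$. Its reduction modulo $q$ is $\theta + \CO(\beta)$. By \eqref{eq:gysin}, multiplication by $\theta$ is bijective on $\HH^*(\sB)$ in large degrees; and $\CO(\beta)$ is nilpotent and commutes with it. So multiplication by $\kappa_1$ is bijective in large degrees. By $q$-adic completeness, the same holds for $\kappa$ on $\HH^*(\sB_q)$, and therefore on $\HH^*(\sB_\bK)$. On the other hand, $\kappa^n = q^{-n}\CO(\omega^{\ast n}) = 0$ over $\bK$. Hence $\HH^{2j}(\sB_\bK) = 0$ for some $j>0$. By semicontinuity, $\HH^{2j}(\sD)$ vanishes on a Zariski neighbourhood of the generic point of $\gamma$.

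The cocycle $\partial_t\mu_t$ lies in $W^1$, so it restricts to zero on the directed subcategory. Its class $\theta_t$ therefore factors through a map
\[
\mathit{Cone}(\sD \otimes_{\sC} \sD \to \sD) \longrightarrow \sD[2].
\]
At $s_0$, such maps form the one-dimensional space $\HH^0(\sB)$, and ours is nonzero because $\theta \neq 0$. It is therefore a quasi-isomorphism at $s_0$, hence on a Zariski neighbourhood. There, the cone of $\theta_t$ is a shift of $\sD \otimes_{\sC} \sD$, which is a perfect bimodule. On the intersection of our two neighbourhoods, $\theta_t^j = 0$. The diagonal is then a direct summand of a shift of the perfect bimodule $\mathit{Cone}(\theta_t^j)$.
\end{proof}

\begin{lemma} \label{th:ks}
The Kodaira-Spencer map $\gamma^*TS \otimes \bK \to \HH^2(\sB_\bK)$ is injective.
\end{lemma}

\begin{proof}
Consider the cone of the underlying chain map $\gamma^*TS[-2] \to \CC/W^2$, a finite complex of free $\bC[[q]]$-modules. At $q = 0$ we have $\HH^1(\sB) = 0$. Moreover, the classes $\theta,\CO(D_1),\dots,\CO(D_r)$ are linearly independent, by Proposition \ref{th:hh} and the Lefschetz theorem. So the cone has $H^1 = 0$ at $q = 0$. By semicontinuity, the same holds over $\bK$.
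\end{proof}

\subsection{Periods}
Let $\sH \to S^\circ$ be periodic cyclic homology of parity $n-1$. Along $\gamma$, it is described by Scholium \ref{th:hodge}(b). After shrinking $S^\circ$, we may assume that it is the complement of a hypersurface $\{h = 0\}$, and that the line bundle $F_0 \subset \sH$ has a generator $\Omega$.

\begin{proof}[Proof of Theorem \ref{th:main}(iii)]
Since $f = q + \cdots$, we can parametrize $\gamma$ by $t$, as $x_k = G_k(t)$. Let $j$ be the order of vanishing of $h$ along $\gamma$. Introduce coordinates $(v,t)$ by
\[
x_k = (\text{Taylor polynomial of $G_k$ of degree } j+1) + t^{j+1}v_k.
\]
Then $h$ is $t^j$ times a unit near the origin, and $\gamma$ is given by a formal series $v(t)$ with $v(0) = 0$. On a small polydisc, $\sH$ has regular singularities along $t = 0$ and no other singularities. By \cite{deligne}, it has a meromorphic frame in which the connection is $d + A\,dt/t$, with $A$ constant. In that frame, a flat section of $\sH^\vee$ along $\gamma$ with coefficients in $\bC((t))[\log t]$ actually has coefficients in $\bC[t^{\pm1},\log t]$. Hence, it extends to a flat section over the punctured polydisc, with the same coefficients.

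The quantum connection preserves $H^{\geq 4}(\bar M)$. On the quotient $H^0 \oplus H^2$, it maps $1$ to $-\omega$, and kills $H^2(\bar M;\bC)$. Let $\ell_0$ be the projection to $H^0$. Then $\ell_0$ is flat, and so is
\[
\ell_\alpha = \alpha - (\alpha \cdot \omega)\log(q)\,\ell_0, \qquad \alpha \in H_2(\bar M;\bC).
\]
Extend these functionals as above, and set $\varpi_0 = \ell_0(\Omega)$, $\varpi_\alpha = \ell_\alpha(\Omega)$. They are polynomials in $\log t$, whose coefficients are convergent meromorphic functions with poles along $t = 0$. Along $\gamma$, $\Omega$ is a nonzero multiple of $1 \in H^0$, so
\begin{equation} \label{eq:period-map}
\varpi_\alpha/\varpi_0 = -(\alpha \cdot \omega)\log q.
\end{equation}

Consider those $\alpha$ with $\alpha \cdot \omega = 0$. Then $\varpi_\alpha$ has no logarithmic term, and vanishes on $\gamma$. For a tangent vector $\xi$ along $\gamma$, $d\varpi_\alpha(\xi) = \ell_\alpha(\nabla_\xi\Omega)$ is the pairing of $\alpha$ with the $H^2$-component of $\nabla_\xi\Omega$. By Scholium \ref{th:hodge} and Lemma \ref{th:ks}, that component depends injectively on $\xi$. So the common kernel of these $d\varpi_\alpha$ has dimension at most one, and must be the tangent line of $\gamma$.

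After clearing poles, we can therefore choose $r$ convergent equations $\Phi(v,t) = 0$ which are solved by $v(t)$, and such that $\det(\partial\Phi/\partial v)$ vanishes to some finite order $e$ along that solution. By Taylor expansion, any formal solution which agrees with $v(t)$ modulo $t^{e+1}$ is equal to it. Artin's approximation theorem \cite{artin} provides a convergent solution with that property. Hence $v(t)$ converges, and so do the $G_k(t)$.

Finally, take $\alpha \cdot \omega = 1$ in \eqref{eq:period-map}. It shows that $\log(q/t)$ is a convergent series in $t$. Then so is $q$, and the inverse series $t = f(q)$ converges as well. It follows that $g_k = G_k(f)$ for $k>0$, and $g_0 = (f/q)^\iota$, converge.
\end{proof}

Corollary \ref{th:holomorphic} follows from this, Lemma \ref{th:smooth} and Scholium \ref{th:hodge}(b), since $h(\gamma(q)) \neq 0$ for all small $q \neq 0$.

\section{The Schwarzian equation\label{sec:lefschetz}}

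\subsection{Seidel's equations}
We have $H^2(\tilde E) = H^2(X) \oplus \bZ P$, where $P = [\bar M]$ is the class of the fibre. Use Novikov monomials $Q^AQ_1^k$, in which $k$ is the degree over $\bP^1$. Let $z^{(k)} \in H^{4-2k}(\tilde E)$ be the generating series of one-pointed genus zero invariants of degree $k$. The class $z^{(1)}$ defines a derivation $\partial$ of the Novikov ring, which multiplies each monomial by the pairing of its exponent with $z^{(1)}$.

Let $A_0,\dots,A_r$ be the basis dual to $D_0,\dots,D_r$. In \cite[Theorem 1.15]{seidel8}, $g_k$ comes from the solution of $\partial g = 0$ with leading term $Q^{A_k}$, and $f$ from a solution of
\begin{equation} \label{eq:schwarz}
\partial\big(\partial^2f/\partial f\big) - \tfrac12\big(\partial^2f/\partial f\big)^2 + 8z^{(2)} = 0
\end{equation}
which is independent of $Q_1$. In both cases, one then sets $Q^A = q^{|A|}$. (For $\iota>1$, one has to adjoin an $\iota$-th root of $Q^{A_0}$ in order for such an $f$ to exist.)

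\begin{proof}[Proof of Theorem \ref{th:schwarz}]
View $\tilde E$ as a hypersurface in $X \times \bP^1$, in the class $c + P$, where $c = c_1(X)$. Write $\log y \in H^2(X)$ for the class defined by $(\log y) \cdot A = \log(y^A)$, and form
\[
I = e^{(\log y + P\log y_1)/z}\sum_{A,\ k \geq 0} J_A(z)\,\frac{\prod_{j=1}^{|A|+k}(c+P+jz)}{\prod_{j=1}^k(P+jz)^2}\,y^Ay_1^k.
\]
Let $\vartheta$ be the vector field with $\vartheta y^A = |A|y^A$, and $\vartheta_1 = y_1\partial_{y_1}$. Set $\phi = \vartheta F/F$. Only $k = 0,1$ contribute to the first two orders in $z^{-1}$. Expanding, we get $I = F\big(1 + (\sigma+\tau)/z + O(z^{-2})\big)$, where
\[
\sigma = y_1(1+\phi), \qquad \tau = \log y + l + (\log y_1 + l_1)P,
\]
with $l$ as in \eqref{eq:periods}, and $l_1 = F^{-1}\sum_A |A|!\,H_{|A|}a_Ay^A$. The quantum Lefschetz theorem \cite{cg,coates} says that, after restriction to $\tilde E$, a hypergeometric modification with this asymptotic form satisfies
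\[
I = Fe^{\sigma/z}J_{\tilde E}(\tau).
\]
Here, $\tau = \log Q + P\log Q_1$ defines the Novikov variables. Recall that $J_{\tilde E} = L(1)$ for an invertible operator $L(\tau)$, whose derivative in direction $a \in H^2$ is $z^{-1}L \circ (a\,\ast)$.

Since $P^2 = 0$, comparing consecutive values of $k$ in the definition of $I$ gives
\[
(z\vartheta_1)^2I = y_1z(\vartheta + \vartheta_1 + 1)I.
\]
We have $\vartheta_1\tau = P$ and $\vartheta_1\sigma = \sigma$. After removing the factor $Fe^{\sigma/z}L$, the equation becomes
\[
(P+\sigma) \ast (P+\sigma) + z\sigma = y_1\big((\vartheta+\vartheta_1)\tau + \vartheta\sigma + \sigma + z(1+\phi)\big).
\]
By the divisor axiom, $P \ast P = z^{(1)} + 4z^{(2)}$. Separating cohomological degrees yields
\begin{equation}
z^{(1)} = y_1(\vartheta+\vartheta_1)\tau - 2\sigma P, \qquad 4z^{(2)} = y_1^2(\vartheta\phi - \phi - \phi^2).
\end{equation}
By definition, $\partial\tau = z^{(1)}$. So the first formula says that $\partial = y_1(\vartheta+\vartheta_1) - 2\sigma\vartheta_1$, or equivalently
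\[
\partial y^A = |A|\,y_1y^A, \qquad \partial y_1 = -y_1^2(1+2\phi).
\]
In particular, $\partial y^{A_k} = 0$ for $k>0$, which identifies Seidel's $g_k$ with $g_{\cl,k}$.

Let $w = (y^{A_0})^{1/\iota}$, so that $\partial w = y_1w$. Using $\partial F = y_1\phi F$, we compute
\[
\partial^2F = y_1^2(\vartheta\phi - \phi - \phi^2)F = 4z^{(2)}F, \qquad \partial(F^2\partial w) = 0.
\]
It follows that both $F$ and $Fw$ solve
\begin{equation} \label{eq:linear}
\partial^2s = 4z^{(2)}s.
\end{equation}
Their quotient $w$ therefore solves \eqref{eq:schwarz}, and it specializes to $f_{\cl}$.

The hypothesis of \cite[Theorem 1.3]{seidel8} is that $q^{-1}[\delta\tilde E] = \psi z^{(1)} - \eta P$ for series $\psi,\eta$, after specializing to $Q^A = q^{|A|}$ and $Q_1 = q^{-1}$. In that case, $\partial$ descends to an operator which acts as $\psi^{-1}(\partial_q + k\eta)$ on terms of degree $k$ over $\bP^1$. Then \eqref{eq:linear} turns into
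\begin{equation} \label{eq:ode}
s'' + (\eta - \psi'/\psi)s' - 4z^{(2)}\psi^2s = 0.
\end{equation}
This is the linear equation underlying the Schwarzian equation in that theorem. It has solutions $F$ and $Ff_{\cl}$.
\end{proof}

\subsection{Comparison}
We finally turn to the conditional result. Work over $\bQ$, and let $\sC_q \subset \sB_q$ be the directed subcategory. Let $\epsilon_q: \sC_q^\vee[-n] \to \sC_q$ be the connecting map of that inclusion, composed with the quasi-isomorphism $\sC_q^\vee[-n] \simeq \sP_q$ from \cite{seidel8}. The statement we assume, \cite[Proposition 2.18]{seidel8}, says that the class $[\partial_q\mu] \in \HH^2(\sC_q)$ vanishes, and that in a resulting trivialization of $\sC_q$, the class of $\epsilon_q$ solves \eqref{eq:ode}.

\begin{proof}[Proof of Corollary \ref{th:conditional}]
For degree reasons, the isomorphism \eqref{eq:model} preserves directed subcategories. On the right hand side, the directed subcategory depends only on the $g_k$. Suppose that $g_k = 1 + a_kq^j + \cdots$ for $k = 1,\dots,r$, with some $a_k \neq 0$. Vanishing of $[\partial_q\mu]$, at order $q^{j-1}$, implies that $\sum_k a_k\CO(D_k)$ restricts to zero in $H^2(N)$. By \eqref{eq:gysin}, it is then a multiple of $\theta$, which contradicts Proposition \ref{th:hh}. So all these $g_k$ are equal to $1$, and \eqref{eq:model} trivializes $\sC_q$. Since $\HH^1(\sC) = 0$, any two trivializations induce the same connection on $H^0(K_1)[[q]]$.

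Let $\epsilon_0,\epsilon_1 \in H^0(K_1)$ be the classes given by the weight one parts of $\mu_{(0)}$ and $\mu_{(1)}$. The first is the image of the identity under $K_0 \to K_1$, so it is nonzero by \eqref{eq:k-triangle}. It is also the image of the Hochschild coboundary obtained by multiplying each part of $\mu_{(0)}$ by its weight. By \eqref{eq:graded}, $H^2(W^1) \to H^0(K_1)$ is injective. If $\epsilon_1$ were a multiple of $\epsilon_0$, it would follow that $\theta = 0$. Hence the two classes are linearly independent.

The automorphisms of $\sC_q^\vee$ are scalars, since $\HH^0(\sC) = \bQ$. Therefore $\epsilon_q = s(\epsilon_0 + f\epsilon_1)$ for some $s \in \bQ[[q]]^\times$. By assumption, $s$ and $sf$ solve \eqref{eq:ode}. Comparing with the solutions $F$ and $Ff_{\cl}$ shows that $f_{\cl} = f/(1+bf)$, where $b$ is the difference of the $q^2$-coefficients of $f$ and $f_{\cl}$. If $\iota>1$, both coefficients are zero. If $\iota = 1$, that of $f$ is an integer, and that of $f_{\cl}$ is $-\sum_{|A|=1} b_A \cdot A_0$. This is also an integer, since it counts spheres of minimal Chern number meeting an integral cycle.
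\end{proof}

\end{document}
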